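# Gradient self-improvement for porous medium and doubly nonlinear systems: all exponents and very weak solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gianazza and Schwarzacher proved higher integrability of $Du^{(m+1)/2}$ for nonnegative solutions of degenerate equations of porous medium type. We prove a Caccioppoli inequality above the natural exponent that contains their theorem. It holds on arbitrary cylinders and for every doubly nonlinear system $\partial_t(|v|^{q-1}v)=\operatorname{div}A$ of $p$-growth, with $p>1$ and $q>0$. This settles higher integrability for Trudinger's system for all $p$, and covers unbounded solutions in the subcritical range. We also prove self-improvement from below the natural exponent. For supercritical porous medium systems, $Du^m\in L^{2-\varepsilon}$ implies $Du^m\in L^{2+\varepsilon}$, with $\varepsilon$ of optimal order in the ellipticity ratio. The proofs use no intrinsic cylinders.

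## 1. Introduction

### 1.1 Setting

Let $n,N\ge1$, let $\Omega\subset\mathbb R^n$ be open, and put $\Omega_T=\Omega\times(0,T)$. For $y\in\mathbb R^N$ write $y^\alpha=|y|^{\alpha-1}y$. Let $V^s=L^s_{\rm loc}(0,T;W^{1,s}_{\rm loc}(\Omega))$. Put $p^*=np/(n-p)$ if $p<n$, and $p^*=\infty$ otherwise.

Fix $p>1$, $q>0$ and $\theta\ge1$, with **$\theta=1$ or $q=1$**. For $v:\Omega_T\to\mathbb R^N$ put $w=v^\theta$. We study
$$\partial_t v^q-\operatorname{div}A=f\quad\text{in }\mathcal D'(\Omega_T),\tag{1.1}$$
where $A$ is any measurable matrix field such that, almost everywhere,
$$A\cdot Dv\ge |Dw|^p-F^p,\qquad |A|\le L|v|^{\theta-1}(|Dw|+F)^{p-1}.\tag{1.2}$$
Throughout, $L\ge1$, $0\le F\in L^p_{\rm loc}$ and $f\in L^{(p\theta)'}_{\rm loc}$. If $\theta>1$, then $Dv$ is defined from $v=w^{1/\theta}$ by the chain rule on $\{w\ne0\}$, and is zero elsewhere.

A *weak solution* is a solution with $w\in V^p$ and $v\in L^{q+1}_{\rm loc}$. A coercivity constant can be removed by rescaling time, so $L$ is the ellipticity ratio. A right-hand side in divergence form can be absorbed into $A$ and $F$ by Young's inequality.

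The main examples are:

- the equations of Gianazza and Schwarzacher [GS1]: $p=2$, $q=1$, $\theta=\frac{m+1}2$, $v=u$;
- porous medium systems with flux comparable to $Du^m$: $p=2$, $q=\frac1m$, $\theta=1$, $v=u^m$;
- $p$-parabolic systems ($q=\theta=1$) and Trudinger's system ($q=p-1$, $\theta=1$).

For $\theta=1$, the range $q+1<p^*$ is called *supercritical*. For porous medium systems it is $m>m_c:=\frac{(n-2)_+}{n+2}$.

### 1.2 Previous results

**Porous medium systems.** The main theorem of [GS1] gives $u^{(m+1)/2}\in V^{2+\varepsilon}$ when $m>1$, $N=1$, $u\ge0$ and $f\ge0$. Bögelein, Duzaar, Korte and Scheven [BDKoS] proved $u^m\in V^2\Rightarrow u^m\in V^{2+\varepsilon}$ for systems with $m\ge1$. The range $m_c<m<1$ was treated in [GS2] and [BDS1].

Bögelein, Duzaar, Gianazza and Liao [BDGL1] reached $m\le m_c$ under three extra assumptions, which together force $u$ to be locally bounded:

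- $u\in L^r_{\rm loc}$ for some $r>n(1-m)/2$;
- a directional sign condition on $A$;
- divergence-form data integrable to a power greater than $n+2$.

**Other exponents.** Kinnunen and Lewis [KL1] treated $q=1$, $p>\frac{2n}{n+2}$. Smaller $p$ is treated in [BDGL2], under three analogous assumptions and, for systems, with $A$ independent of the solution.

For doubly nonlinear systems, [BDS2] covers $0<q\le1$, $p>\frac{2n}{n+2}$. The paper [MSS] covers the supercritical exponents with $1<q<\max\{\frac{n+2}{n-2},1+\frac{2p}n\}$. Li [Li] proves local boundedness and higher integrability in a subcritical range. I have not seen the full text of [Li] and do not compare its hypotheses in detail.

For Trudinger's system, [BDKiS] covers $\frac{2n}{n+2}<p<\frac{2n}{(n-2)_+}$. Saari and Schwarzacher [SS] removed the upper bound for nonnegative scalar solutions. Its removal for systems is stated as an open problem in [SS] and [MSS].

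**Below the natural exponent.** For $q=\theta=1$ and $p>\frac{2n}{n+2}$, Kinnunen and Lewis [KL2] proved that solutions in $V^{p-\varepsilon}\cap L^2_{\rm loc}$ are weak solutions. I know of no such result for porous medium or doubly nonlinear structures with measurable coefficients.

### 1.3 New results

Some statements use the condition
$$\theta=1\quad\text{and}\quad q<p^*.\tag{R}$$
When $\theta=1$, it holds in the whole supercritical range and somewhat beyond it.

**Theorem 1.** There are $\varepsilon_0>0$ and $C$, depending only on $n,N,p,q,\theta,L$, with the following property. Let $v$ be a weak solution. Let $Q=B_R\times(t_0-S,t_0)\Subset\Omega_T$ be any cylinder and $Q'=B_{R/2}\times(t_0-S/2,t_0)$. Then for $p<s\le p+\varepsilon_0$,
$$\iint_{Q'}|Dw|^s\le C\iint_Q\Big(\frac{|w|^p}{R^p}+\frac{|v|^{q+1}}S+F^p+\big(R^{1/\theta}|f|\big)^{(p\theta)'}\Big)^{s/p}.\tag{1.3}$$
Under (R) one can take $\varepsilon_0=c_*/L$ with $c_*=c_*(n,N,p,q)>0$.

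**Corollary 2.** Let $v$ be a weak solution with $F^p+|f|^{(p\theta)'}\in L^{1+\eta}_{\rm loc}$ for some $\eta>0$. Assume that $q+1<\theta p^*$ or that $|v|^{q+1}\in L^{1+\eta}_{\rm loc}$. Then $w\in V^{p+\varepsilon}$ with $\varepsilon=\varepsilon(n,N,p,q,\theta,L,\eta)>0$.

This has the following consequences.

1. The main theorem of [GS1], where $f\in L^{(m+1)/(m-1)}_{\rm loc}$, holds for signed and vector-valued $u$ and $f$.
2. Higher integrability holds in the entire supercritical range. In particular it holds for Trudinger's system for every $p>1$, which solves the problem in [SS, MSS].
3. For $m\le m_c$ it suffices that $u\in L^r_{\rm loc}$ for some $r>m+1$. No directional condition is needed, the data need only be slightly better than $L^2$, and $u$ may be unbounded. The higher integrability conclusion of [BDGL2] is extended in the same way, and $A$ may depend on the solution.

**Theorem 3 (very weak solutions).** Assume (R). There is $c_*=c_*(n,N,p,q)>0$ such that every solution $v\in V^{p-c_*/L}\cap L^{q+1}_{\rm loc}$ of (1.1)–(1.2) belongs to $V^p$.

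This covers porous medium systems with $m>\frac{(n-2)_+}{2n}$. It also covers $p$-parabolic and Trudinger systems for all $p>1$. I do not know whether it holds for $q\ge p^*$.

**Corollary 4.** Let $m>m_c$. There is $c_*=c_*(n,N,m)>0$ with the following property. Suppose $u\in L^{m+1}_{\rm loc}$, $u^m\in V^{2-c_*/L}$, and
$$\partial_tu=\operatorname{div}A,\qquad A\cdot Du^m\ge|Du^m|^2,\qquad |A|\le L|Du^m|.$$

(a) Then $u^m\in V^{2+c_*/L}$.

(b) If $m>1$, $N=1$ and $u\ge0$, then for every $\alpha\in(\frac{m-1}2,m]$ we have $u^\alpha\in V^{2+\varepsilon}$ with $\varepsilon=\varepsilon(n,m,L,\alpha)>0$.

Section 7 shows that the order $1/L$ is optimal for systems on both sides of $2$, and that the threshold $\frac{m-1}2$ is optimal.

### 1.4 Method

Testing with a Lipschitz truncation and integrating over its level goes back to Acerbi–Fusco [AF] and Lewis [Le]. In parabolic problems the truncation is usually built in space-time, as in [KL2].

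We instead work at each fixed time and *minimize a relative entropy* over $\lambda$-Lipschitz maps. The time derivative of the minimum does not involve the time derivative of the minimizer, so no time regularity of the truncation is needed. The key fact, Proposition 3.1, is that every minimizer equals $w$ where the spatial maximal function of $Dw$ is small.

## 2. Notation and three tools

We write $\langle\varphi\rangle_U$ for the mean of $\varphi$ over $U$. The following standard inequalities hold for $\alpha>0$, with constants depending on $\alpha$:
$$|y^\alpha-z^\alpha|\simeq(|y|+|z|)^{\alpha-1}|y-z|,\tag{2.1}$$
$$(y^\alpha-z^\alpha)\cdot(y-z)\simeq\frac{\alpha|y|^{\alpha+1}+|z|^{\alpha+1}}{\alpha+1}-y^\alpha\cdot z\simeq(|y|+|z|)^{\alpha-1}|y-z|^2.\tag{2.2}$$

Fix $Q=B\times I\Subset\Omega_T$ with $B=B_R$, and translate time so that $I=(0,S)$. Put
$$k=p+1,\quad d(x)=\operatorname{dist}(x,\partial B),\quad \omega=(d/R)^k,\quad \zeta=(t/S)^k,\quad d\mathfrak m=\zeta\omega\,dx\,dt.$$
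Then $|D\omega|\le k\omega/d$ and $\zeta'=k\zeta/t$. On $B_{d(x)/2}(x)$ the weight $\omega$ varies by a factor of at most $3^k$. For $\sigma\ge1$ define
$$\mathcal M\varphi(x)=\sup_{0<r\le d(x)/2}\langle|\varphi|^\sigma\rangle_{B_r(x)}^{1/\sigma}.$$

**Lemma 2.1.** Let $\sigma<p$ and $p_0=(\sigma+p)/2$. Call $\Psi:[0,\infty)\to[0,\infty)$ *admissible* if $\Psi(0)=0$, $\Psi(r)/r^{p_0}$ is nondecreasing and $\Psi(r)/r^{p+1}$ is nonincreasing. For such $\Psi$,
$$\int_B\Psi(\mathcal M\varphi)\,\omega\le C(n,p,\sigma)\int_B\Psi(|\varphi|)\,\omega .$$

*Proof.* The function $(\mathcal M\varphi)^\sigma$ is at most $3^k$ times the centered maximal function of $|\varphi|^\sigma$ for the measure $\omega\,dx$. Besicovitch's covering theorem therefore gives
$$\int_{\{\mathcal M\varphi>2r\}}\omega\le Cr^{-\sigma}\int_{\{|\varphi|>r\}}|\varphi|^\sigma\omega.$$
Take $r=2^i$, multiply by $\Psi(2^{i+2})\le C\Psi(2^i)$, and sum over $i\in\mathbb Z$. Finally use $\sum_{2^i<r}2^{-i\sigma}\Psi(2^i)\le Cr^{-\sigma}\Psi(r)$. ∎

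The next lemma is a version of Danskin's envelope theorem.

**Lemma 2.2.** Let $K$ be a compact metric space. Let $J,\dot J:I\times K\to\mathbb R$ be measurable in $t$ and, for a.e. $t$, continuous in $\psi\in K$. Assume that $|J|+|\dot J|\le h(t)$ with $h\in L^1(I)$, and that $\partial_tJ(\cdot,\psi)=\dot J(\cdot,\psi)$ in $\mathcal D'(I)$ for every $\psi$.

Then $E(t)=\min_KJ(t,\cdot)$ belongs to $W^{1,1}(I)$. If, for a.e. $t$, every minimizer $\psi$ satisfies $\dot J(t,\psi)\le\beta(t)$, then $E'\le\beta$ a.e. The same holds with both inequalities reversed.

*Proof.* Let $(\psi_i)$ be dense in $K$ and put $E_j=\min_{i\le j}J(\cdot,\psi_i)$. Then $E_j\in W^{1,1}(I)$. For a.e. $t$ we have $E_j'(t)=\dot J(t,\psi_{i(j,t)})$, where $i(j,t)$ attains the minimum.

We have $E_j\to E$ a.e. and $|E_j'|\le h$. Hence $E\in W^{1,1}(I)$, and Fatou's lemma on subintervals gives $\liminf E_j'\le E'\le\limsup E_j'$ a.e. For fixed $t$, every limit point of $\psi_{i(j,t)}$ is a minimizer. Compactness of $K$ and continuity of $\dot J$ finish the proof. ∎

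**Lemma 2.3.** Let $\mu>0$ and $p<\varkappa<p^*$. Let $\varepsilon\ge0$ be so small that $s=p-\varepsilon>1$ and $\varkappa<s^*$. Suppose $w,Dw,h\in L^s(Q')$, $h\ge1$, and $\operatorname{ess\,sup}_t\int_{B_{R/2}}|w|^\mu h^{-\varepsilon}<\infty$. Then $w\in L^{r(\varepsilon)}(Q')$, where $r(\varepsilon)$ depends continuously on $\varepsilon$ and
$$r(0)=p+\mu(1-p/\varkappa).$$

*Proof.* Put $a=\frac{s(\varkappa-s)}{\varkappa p-\varepsilon s}$, $b=\frac{s^2}{\varkappa p-\varepsilon s}$ and $r(\varepsilon)=a\mu+b\varkappa$. Then $a+a\varepsilon/s+b=1$ and $a\varepsilon+b\varkappa=s$. On each time slice, the inequalities of Hölder and Sobolev give
$$\int|w|^{r(\varepsilon)}\le\Big(\int|w|^\mu h^{-\varepsilon}\Big)^a\Big(\int h^s\Big)^{a\varepsilon/s}\Big(\int|w|^\varkappa\Big)^b\le C\|h\|_{L^s}^{a\varepsilon}\|w\|_{W^{1,s}}^{b\varkappa}.$$
The right side is integrable in time. ∎

## 3. Best Lipschitz approximations

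This section involves no differential equation. For $\mu>0$ put
$$b(y,z)=|y^{\mu/2}-z^{\mu/2}|^2,\qquad \phi_z(h)=(|z|+h)^{\mu-2}h^2,\qquad\phi_z(0)=0.$$
By (2.1), $b(y,z)\simeq\phi_z(|y-z|)$. Also $\sqrt b$ is a metric, and $h\phi_z'(h)/\phi_z(h)$ lies between $\min(\mu,2)$ and $\max(\mu,2)$.

Let $e:\mathbb R^N\times\mathbb R^N\to[0,\infty)$ be continuous. Assume that for some $\ell\ge1$ and $C_0$,
$$C_0^{-1}b\le e\le C_0b,\tag{E1}$$
$$|e(y,a)-e(y,z)|\le C_0\,\phi_z(h)\Big(\frac{|y-z|}h\Big)^\ell\quad\text{if }h>0\text{ and }|a-z|\le h\le|y-z|.\tag{E2}$$
Define $\mathcal M$ with $\sigma=\max\{1,\frac{n\ell}{n+\ell}\}$, so that $W^{1,\sigma}\subset L^\ell$ on balls. For $\lambda,\delta>0$ let
$$K_\lambda=\{\psi\in C(\overline B,\mathbb R^N):\ \operatorname{Lip}\psi_l\le\lambda,\ \ |\psi_l|\le\delta\lambda d\ \text{ for }l=1,\dots,N\}.$$
This set is convex, and compact in the uniform norm.

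**Proposition 3.1.** There are $\delta,\kappa\in(0,1)$, depending only on $n,N,k,\mu,\ell,C_0$, with the following property. Let $w\in W^{1,\sigma}(B)\cap L^\mu(B)$ and $\lambda>0$. If $\psi$ minimizes $\int_B\omega\,e(w,\psi)$ over $K_\lambda$, then
$$\psi=w\quad\text{a.e. on }\{\mathcal M|Dw|+|w|/d\le\kappa\lambda\}.$$

*Proof.* Let $\delta=1/(16j)$ and $\kappa\le\delta/2$. The integer $j\ge2$ and then $\kappa$ are chosen at the end, and the constants below do not depend on them.

Let $x$ be a Lebesgue point of $w$ in the stated set. Put $z=w(x)$ and $\phi=\phi_z$, and suppose that $\psi(x)\ne z$. Balls $B_\rho$ in this proof are centered at $x$.

*Step 1: choice of a radius.* Let $\Gamma(\rho)=\max_l\max_{\overline B_\rho}|\psi_l-z_l|$. This function is continuous and $\Gamma(0)>0$. For $d(x)/4\le\rho\le d(x)/2$,
$$\Gamma(\rho)\le(\tfrac32\delta+\kappa)\lambda d(x)\le\frac{\lambda\rho}{2j}.$$
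Let $r$ be the largest solution of $\Gamma(r)=\lambda r/(2j)$ in $(0,d(x)/4]$. With $\tau=r/j$ we then have
$$\Gamma(r)=\lambda\tau/2,\qquad \Gamma(2r)\le\lambda\tau.$$
Put $h=\sqrt N\lambda\tau$ and $\Sigma=\omega(x)\phi(h)r^n$. For $1\le i\le j$ put
$$r_i=r+i\tau,\qquad U_i=\int_{B_{r_i}}\omega\,\phi(|\psi-z|).$$
On $B_{2r}$ we have $|\psi-z|\le h$. By the Lipschitz bound, $|\psi-z|\ge\lambda\tau/4$ on some ball of radius $\tau/4$ inside $B_{r_1}$. Hence
$$U_j\le C\Sigma,\qquad U_1\ge C^{-1}j^{-n}\Sigma.\tag{3.1}$$

*Step 2: the error term.* Telescoping the means over dyadic balls gives $|z-\langle w\rangle_{B_{2r}}|\le Cr\kappa\lambda$. The Sobolev–Poincaré inequality then gives
$$\langle|w-z|^\ell\rangle_{B_{2r}}^{1/\ell}\le Cr\kappa\lambda\le Cj\kappa h.$$
Put $\Theta(t)=t^{\min(\mu,1)}+t^\ell$. By Hölder's inequality,
$$\mathrm{Err}:=\phi(h)\int_{B_{2r}}\omega\,\Theta\Big(\frac{|w-z|}h\Big)\le C\,\Theta(j\kappa)\,\Sigma.\tag{3.2}$$

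*Step 3: a pointwise inequality.* We claim that there is $C_1>0$ such that, for $|\tilde a-z|\le|a-z|\le h$ and all $y$,
$$\phi(|a-z|)\le C_1\big[e(y,a)-e(y,\tilde a)\big]+C\phi(|\tilde a-z|)+C\phi(h)\,\Theta\Big(\frac{|y-z|}h\Big).\tag{3.3}$$
By (E1) and the triangle inequality for $\sqrt b$,
$$\phi(|a-z|)\le C_1e(y,a)+C\phi(|y-z|),\qquad e(y,\tilde a)\le C\phi(|\tilde a-z|)+C\phi(|y-z|).$$
If $|y-z|\le h$, then $\phi(|y-z|)\le\phi(h)\Theta(|y-z|/h)$, and (3.3) follows. If $|y-z|>h$, the left side of (3.3) is at most $\phi(h)$. By (E2) the bracket has modulus at most $2C_0\phi(h)(|y-z|/h)^\ell$. So (3.3) holds in this case too.

*Step 4: comparison.* Fix $1\le i<j$ and let $\varrho(x')=\lambda(|x'-x|-r_i)_+$. Define $\tilde\psi=\psi$ outside $\overline B_{2r}$, and on $\overline B_{2r}$ put
$$\tilde\psi_l=z_l+\max\{-\varrho,\min\{\varrho,\psi_l-z_l\}\}.$$
Then $\tilde\psi=z$ on $B_{r_i}$. Since $\Gamma(2r)\le\lambda\tau$, we have $\tilde\psi=\psi$ outside $B_{r_{i+1}}$.

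Each $\tilde\psi_l$ is $\lambda$-Lipschitz and lies between $z_l$ and $\psi_l$. On $B_{2r}$ we have $|z_l|\le\kappa\lambda d(x)\le\delta\lambda d$. Hence $\tilde\psi\in K_\lambda$.

Insert $(y,a,\tilde a)=(w,\psi,\tilde\psi)$ in (3.3) and integrate against $\omega$ over $B_{r_{i+1}}$. By minimality, the bracket has nonpositive integral. Therefore
$$U_i\le C_2(U_{i+1}-U_i)+C_2\,\mathrm{Err}.$$
We now use Widman's hole-filling device. With $\vartheta=C_2/(1+C_2)<1$ we get $U_i\le\vartheta(U_{i+1}+\mathrm{Err})$, and so $U_1\le\vartheta^{j-1}U_j+C_2\mathrm{Err}$. By (3.1) and (3.2),
$$1\le Cj^n\vartheta^{j-1}+Cj^n\,\Theta(j\kappa).$$
Choose $j$ so that the first term is less than $\frac12$. Then choose $\kappa$ so that the second is less than $\frac12$. This is a contradiction. ∎

## 4. The entropy

### 4.1 Definition

Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $v,c\in\mathbb R^N$ define
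$$\mathcal E(v,c)=\frac{q|v|^{q+1}+|c|^{q+1}}{q+1}-\chi(\xi)\,v^q\cdot c,\qquad \xi=\frac{|v|}{M|c|}.$$
The last term is zero if $c=0$.

Under (R) we take $M=\infty$, meaning $\xi\equiv0$. Then $\mathcal E$ is the usual Bregman distance. In all other cases $M$ is a large finite number, fixed below. The cutoff limits the influence of large values of $v$ on the minimizer.

The gradient of $\mathcal E$ with respect to the variable $u=v^q$ is
$$P(v,c)=v-Y(v,c),\qquad Y(v,c)=\chi(\xi)c+\frac{\xi\chi'(\xi)}q\,\frac{(v\cdot c)\,v}{|v|^2}.$$
If $M=\infty$, then $Y=c$. If $M<\infty$, then $Y$ is positively $1$-homogeneous and smooth away from $(0,0)$. It equals $c$ for $\xi\le1$ and vanishes for $\xi\ge2$. Differentiating gives
$$|Y|\le C_q|c|,\qquad|\partial_vY|\le C_q/M,\qquad|\partial_cY|\le C_q\mathbf 1_{\{|v|\le2M|c|\}}.\tag{4.1}$$
In both cases $P$ is globally Lipschitz.

By (2.1) and (2.2) there is $c_q>0$ with $(v-v')\cdot(v^q-v'^q)\ge c_q|v-v'||v^q-v'^q|$. When (R) fails we fix
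$$M=\max\{2(q+1)/q,\ C_q/c_q,\ 2^pC_qL\}.\tag{4.2}$$
Then $P(v,v)=0$ and $(P(v,c)-P(v',c))\cdot(v^q-v'^q)\ge0$. Thus **$\mathcal E$ is convex as a function of $u=v^q$**.

From now on,
$$\mu=\frac{q+1}\theta,\qquad e(y,a)=\mathcal E(y^{1/\theta},a^{1/\theta}).$$
Constants $C$ depend only on $n,N,p,q,\theta,M$, unless stated otherwise. Under (R) they therefore do not depend on $L$.

**Lemma 4.1.** The function $e$ satisfies (E1) and (E2), with $\ell=\max(1,q)$ under (R) and $\ell=1$ otherwise. In both cases $\sigma<p$.

*Proof.* Let $y=v^\theta$ and $a=c^\theta$, so that $b(y,a)=|v^{(q+1)/2}-c^{(q+1)/2}|^2$. If $M=\infty$ or $|v|\le M|c|$, then (E1) follows from (2.1) and (2.2). If $|v|>M|c|$, both $\mathcal E$ and $b$ are comparable to $|v|^{q+1}$, by (4.2).

To prove (E2), let $|a-z|\le h\le|y-z|$. Under (R),
$$e(y,a)-e(y,z)=e(z,a)+(z^q-y^q)\cdot(a-z).$$
The first term lies between $0$ and $C\phi_z(h)$. The modulus of the second is at most
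$$C(|z|+|y-z|)^{q-1}|y-z|\,h\le C\phi_z(h)(|y-z|/h)^{\max(1,q)}.$$
The condition $q<p^*$ gives $\sigma<p$.

Now let $M<\infty$. We have $|\nabla_c\mathcal E|\le C|c|^q$, and $\nabla_c\mathcal E=c^q-v^q$ when $|v|\le2|c|$. The latter applies if $|y-a|\le|a|/2$. By the chain rule and (2.1),
$$|\nabla_ae(y,a)|\le C|a|^{\mu-2}\min\{|a|,|y-a|\}\qquad(a\ne0).$$
If $h\le|z|/2$, integration along the segment from $z$ to $a$ gives
$$|e(y,a)-e(y,z)|\le C|z|^{\mu-2}|y-z|h\le C\phi_z(h)|y-z|/h.$$
If $h>|z|/2$, integration along the segments from $0$ to $a$ and from $0$ to $z$ gives the bound $C(|a|^\mu+|z|^\mu)\le C\phi_z(h)$. So (E2) holds with $\ell=1$, and $\sigma=1$. ∎

We fix $\delta$ and $\kappa$ from Proposition 3.1 for this $e$.

### 4.2 The entropy identity

Let $v$ be a weak solution and put $G=|Dw|+F$. For a time-independent $\psi\in K_\lambda$ put
$$c=\psi^{1/\theta},\qquad X=A\cdot D[P(v,c)].$$
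For $\theta=1$ the derivative is a Sobolev derivative.

For $\theta>1$ we set $X=0$ on $\{w=0\}$, where $A=0$. On $\{w\neq0\}$ we compute the derivative by the chain rule from $\Pi(y,a)=P(y^{1/\theta},a^{1/\theta})$. This function is smooth on $\{y\ne0\}$, because there $Y$ vanishes near $a=0$. By (4.1),
$$|y|^{1-1/\theta}\big(|\partial_y\Pi|+|\partial_a\Pi|\big)\le C.\tag{4.3}$$

In both cases,
$$\begin{aligned}&X=0\ \text{ and }\ P(v,c)=0&&\text{a.e. on }\{w=\psi\},\\ &X\ge\tfrac12|Dw|^p-2F^p-CL\lambda G^{p-1}&&\text{a.e. on }\{w\ne\psi\}.\end{aligned}\tag{4.4}$$
The first line holds because $P(v,v)=0$ and $Dw=D\psi$ a.e. on $\{w=\psi\}$. For the second line, note that $|v|^{\theta-1}|Dv|\le|Dw|$. Hence (1.2), (4.1) and (4.2) give
$$A\cdot(Dv-\partial_vY\,Dv)\ge|Dw|^p-F^p-2^{-p}G^p\ge\tfrac12|Dw|^p-2F^p.$$
The term containing $D\psi$ has modulus at most $CL\lambda G^{p-1}$, by (4.3) if $\theta>1$ and because $P$ is Lipschitz if $\theta=1$. If $\theta>1$, the inequality is trivial on $\{w=0\}$, where $Dw=0$ a.e.

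**Lemma 4.2.** The functions
$$J(t,\psi)=\int_B\omega\,e(w,\psi),\qquad \dot J(t,\psi)=\int_B\big[-\omega X-A\cdot(P(v,c)\otimes D\omega)+\omega f\cdot P(v,c)\big]$$
satisfy the hypotheses of Lemma 2.2 with $K=K_\lambda$.

*Proof.* We have $v\in L^{p\theta}(Q)$, and $A\in L^{(p\theta)'}(Q)$ by Hölder's inequality. Also $|X|\le CLG^{p-1}(G+\lambda)$. This gives the integrable majorant.

Let $\psi_i\to\psi$ in $K_\lambda$. If $\theta=1$, then for a.e. $t$ we have $P(v,\psi_i)\to P(v,\psi)$ uniformly and weakly in $W^{1,p}(B)$. If $\theta>1$, use (4.3), dominated convergence and the weak-* convergence of $D\psi_i$. In both cases $J$ and $\dot J$ are continuous in $\psi$. It remains to prove $\partial_tJ=\dot J$.

*Case $\theta=1$.* We use the convexity argument of Alt and Luckhaus [AL]. Put $u=v^q$ and $\varphi=\omega P(v,\psi)$. Then $\varphi\in L^p(I;W^{1,p}_0(B))\cap L^{q+1}(Q)$. By density, for a.e. $t_1<t_2$ and all $\varphi_0\in W_0^{1,p}(B)\cap L^{q+1}(B)$,
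$$\int_B(u(t_2)-u(t_1))\cdot\varphi_0=\int_{t_1}^{t_2}\!\!\int_B(f\cdot\varphi_0-A\cdot D\varphi_0).$$
Convexity in $u$ gives
$$\int_B(u(t+\tau)-u(t))\cdot\varphi(t)\le J(t+\tau,\psi)-J(t,\psi)\le\int_B(u(t+\tau)-u(t))\cdot\varphi(t+\tau).$$
Divide by $\tau$ and let $\tau\downarrow0$. The Steklov averages of $A$ and $f$ converge in $L^{p'}$, and the translates of $\varphi$ converge in $L^pW^{1,p}$. So both outer terms tend to $\dot J$ in $L^1_{\rm loc}(I)$.

*Case $q=1<\theta$.* First replace $c$ by an arbitrary Lipschitz map on $\overline B$. Let a subscript $\rho$ denote mollification in $x$. Since $\partial_tv_\rho=\operatorname{div}A_\rho+f_\rho$,
$$\partial_t\int_B\omega\,\mathcal E(v_\rho,c)=\int_B\big[-A_\rho\cdot D(\omega P(v_\rho,c))+\omega f_\rho\cdot P(v_\rho,c)\big].$$
As $\rho\to0$, we have $v_\rho\to v$ in $L^2\cap L^{p\theta}$ and $(A_\rho,f_\rho)\to(A,f)$ in $L^{(p\theta)'}$. So only the term $X_\rho=A_\rho\cdot D[P(v_\rho,c)]$ needs attention.

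Fix $(x,t)$ and take means over $B_\rho(x)$. Put $z=\langle w\rangle$ and $h=\rho\langle|Dw|^p\rangle^{1/p}$. If $h=0$, then $Dv_\rho=0$. Otherwise Poincaré's inequality, (1.2) and (2.1) give
$$|A_\rho|\le CL(|z|+h)^{1-1/\theta}\langle G^p\rangle^{1/p'},$$
$$|Dv_\rho|\le\frac C\rho\langle|w^{1/\theta}-z^{1/\theta}|\rangle\le\frac C\rho\min\{h^{1/\theta},|z|^{1/\theta-1}h\}\le\frac{Ch}\rho(|z|+h)^{1/\theta-1}.$$
Therefore
$$|X_\rho|\le CL\langle G^p\rangle^{1/p'}\langle|Dw|^p\rangle^{1/p}+C|A_\rho||Dc|.$$
This majorant converges in $L^1(Q)$, and it tends to zero a.e. on $\{w=0\}$.

At a.e. point, the blow-ups $\rho^{-1}(w(x+\rho\,\cdot)-w(x))$ converge in $L^1(B_1)$ to the linear map $Dw(x)$ [EG, §6.1]. If $w(x)\ne0$, the map $y\mapsto y^{1/\theta}$ is differentiable at $w(x)$, and $|y^{1/\theta}-w(x)^{1/\theta}|\le C_x|y-w(x)|$ for all $y$. Hence the blow-ups of $v$ converge in $L^1(B_1)$ to $Dv(x)$, and $Dv_\rho(x)\to Dv(x)$. By generalized dominated convergence,
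$$X_\rho\to\mathbf 1_{\{v\ne0\}}\,A\cdot(\partial_vP\,Dv+\partial_cP\,Dc)\quad\text{in }L^1(Q).\tag{4.5}$$
This proves the identity for Lipschitz $c$.

Apply it to $c_\eta=\max\{|\psi|,\eta\}^{1/\theta-1}\psi$, which tends uniformly to $\psi^{1/\theta}$ as $\eta\downarrow0$. We have $|c_\eta|^{\theta-1}|Dc_\eta|\le|D\psi|$. So by (4.1) the right side of (4.5) is bounded by $CLG^{p-1}(G+\lambda)$, uniformly in $\eta$. At a.e. point it equals $X$ for small $\eta$. Dominated convergence concludes the proof. ∎

## 5. Proofs of Theorem 1 and Corollary 2

With $\mathcal M$ acting on time slices, define on $Q$
$$H=\Big(\frac{|w|^p}{d^p}+\frac{|v|^{q+1}}t+F^p+(R^{1/\theta}|f|)^{(p\theta)'}\Big)^{1/p},\qquad g=\mathcal M|Dw|+H.$$
Then $G\le g$ a.e. Put $\gamma=\min\{1,p-1\}$. For admissible $\Psi$, Lemma 2.1 gives
$$\int\Psi(g)\,d\mathfrak m\le C\int\Psi(|Dw|)\,d\mathfrak m+C\int\Psi(H)\,d\mathfrak m.\tag{5.1}$$
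For $0<\eta<1$, distinguishing the cases $H\le\eta g$ and $H>\eta g$ gives
$$(H/g)^\gamma\,\Psi(g)\le\eta^\gamma\Psi(g)+\eta^{-p-1}\Psi(H).\tag{5.2}$$

**Step 1: the minimal entropy.** Fix $\lambda>0$ and let $E(t)=\min_{K_\lambda}J(t,\cdot)$. For a.e. $t$, let $\psi$ be any minimizer, and put $c=\psi^{1/\theta}$ and $Z=\{w(t)\ne\psi\}$. Up to null sets,
$$\{|Dw|>\sqrt N\lambda\}\subset Z\subset\{g>\kappa\lambda\}.\tag{5.3}$$
The first inclusion holds because $|D\psi|\le\sqrt N\lambda$. The second is Proposition 3.1.

Since $r^\theta\psi\in K_\lambda$ for $0\le r\le1$, the derivative of $r\mapsto\int\omega\,\mathcal E(v,rc)$ at $r=1$ is nonpositive. That is,
$$\int_B\omega\big[|c|^{q+1}-(\chi(\xi)-\xi\chi'(\xi))\,v^q\cdot c\big]\le0.\tag{5.4}$$
The integrand vanishes off $Z$. Young's inequality gives $\int_Z\omega|c|^{q+1}\le C\int_Z\omega|v|^{q+1}$. Hence $E\le C\int_Z\omega|v|^{q+1}$, and so
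$$0\le\zeta'E\le C\zeta\int_{\{g>\kappa\lambda\}}\omega H^p.\tag{5.5}$$

**Step 2: a level-set inequality.** We have $|P(v,c)|\le|v|+C|c|$, $|w|\le dH$ and $|\psi|\le\sqrt N\lambda d$. On $Z$ we also have $\lambda<g/\kappa$. So on $Z$,
$$|A||P||D\omega|\le CL\,\omega\,g^{p-1}\frac{|w|+|\psi|}d\le CL\,\omega\,g^{p-1}(H+\lambda),$$
$$|f||P|\le C|f|(Rg)^{1/\theta}\le CH^{p-1/\theta}g^{1/\theta}\le Cg^{p-\gamma}H^\gamma.$$
Together with (4.4) and (5.3), this gives
$$\dot J(t,\psi)\le-\frac12\int_{\{|Dw|>\sqrt N\lambda\}}\omega|Dw|^p+CL\int_{\{g>\kappa\lambda\}}\omega\,(\lambda g^{p-1}+g^{p-\gamma}H^\gamma).$$
The right side does not depend on the minimizer. By Lemmas 4.2 and 2.2 it bounds $E'(t)$. Since $\zeta(0)=0$ and $E\ge0$, we have $\int_I\zeta E'\ge-\int_I\zeta'E$. With (5.5) we obtain
$$\int_{\{|Dw|>\sqrt N\lambda\}}|Dw|^p\,d\mathfrak m\le CL\int_{\{g>\kappa\lambda\}}(\lambda g^{p-1}+g^{p-\gamma}H^\gamma)\,d\mathfrak m.\tag{5.6}$$

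**Step 3: integration over the level.** Let $0<\varepsilon\le1$ and $\Lambda>0$. The function $\Psi(r)=r^p\min\{r,\Lambda\}^\varepsilon$ is admissible. Multiply (5.6) by $\varepsilon\lambda^{\varepsilon-1}$ and integrate over $(0,\Lambda)$. Fubini's theorem gives
$$\int\Psi(|Dw|)\,d\mathfrak m\le CL\int\big(\varepsilon+(H/g)^\gamma\big)\Psi(g)\,d\mathfrak m.$$
By (5.1) and (5.2), with some $C_3\ge1$,
$$\int\Psi(g)\,d\mathfrak m\le C_3L(\varepsilon+\eta^\gamma)\int\Psi(g)\,d\mathfrak m+CL\eta^{-p-1}\int\Psi(H)\,d\mathfrak m.$$
The left side is finite, since $g\in L^p(\mathfrak m)$ by (5.1). Choose $\varepsilon_0=\eta^\gamma=1/(4C_3L)$. For $\varepsilon\le\varepsilon_0$, absorb the first term on the right and let $\Lambda\to\infty$. With $s=p+\varepsilon$ this yields
$$\int g^s\,d\mathfrak m\le C(L)\int H^s\,d\mathfrak m.$$
Since $s\le k$, we have $\omega d^{-s}\le R^{-s}$ and $\zeta t^{-s/p}\le S^{-s/p}$. Also $\zeta\omega\ge4^{-k}$ on $Q'$. This proves (1.3). Under (R), $C_3$ does not depend on $L$. Theorem 1 is proved. ∎

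**Proof of Corollary 2.** Lemma 4.2 with $\psi=0$ shows that $t\mapsto\int\omega|w|^\mu$ lies in $W^{1,1}(I)$, so it is bounded. Lemma 2.3 with $\varepsilon=0$ and $h=1$ gives $w\in L^r_{\rm loc}$ with $r=p+\mu(1-p/\varkappa)>p$.

If $q+1<\theta p^*$, that is $\mu<p^*$, we can choose $\varkappa>\mu$, and then $r>\mu$. Recall that $|v|^{q+1}=|w|^\mu$. So under either hypothesis the right side of (1.3) is finite for some $s>p$ depending only on the listed quantities. ∎

## 6. Proof of Theorem 3

Here $w=v$ and $M=\infty$. Let $v\in V^s\cap L^{q+1}_{\rm loc}$ with $s=p-\varepsilon$ and $0<\varepsilon\le\min\{\frac12,p-p_0\}$. Define $H$, $g$ and $\gamma$ as in Section 5. Inequalities (5.1) and (5.2) do not use the equation. In particular $H,g\in L^s(\mathfrak m)$. Also $A\in L^1(Q)$.

We cannot test with $v$, so we drop the part of the entropy that does not depend on $\psi$. Put
$$J_0(t,\psi)=\int_B\omega\Big(\frac{|\psi|^{q+1}}{q+1}-v^q\cdot\psi\Big),\qquad E_0(t)=\min_{K_\lambda}J_0(t,\cdot).$$
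The minimizers are those of $\int\omega\,e(v,\psi)$, so Proposition 3.1 and (5.4) still apply. Testing (1.1) with the Lipschitz map $\omega\psi$ gives
$$\partial_tJ_0(t,\psi)=\int_B\big[A\cdot D(\omega\psi)-\omega f\cdot\psi\big].\tag{6.1}$$
This is continuous on $K_\lambda$ and has an integrable majorant. So Lemma 2.2 applies.

**Step 1: a level-set inequality.** Let $\psi$ be a minimizer. Then $\psi=v$ and $D\psi=Dv$ a.e. on $\{g\le\kappa\lambda\}$. Using $R|f|\le H^{p-1}$, we see that the integrand in (6.1) is at least
$$\omega\big(|Dv|^p-CLg^{p-\gamma}H^\gamma\big)\ \text{ on }\{g\le\kappa\lambda\},\qquad -CL\,\omega\,\lambda g^{p-1}\ \text{ on }\{g>\kappa\lambda\}.$$
By Lemma 2.2, the integral of this expression is a lower bound for $E_0'$.

Inequality (5.4) reads $\int\omega|\psi|^{q+1}\le\int\omega\,v^q\cdot\psi$. This and Young's inequality give
$$\frac q{q+1}\int_{\{g\le\kappa\lambda\}}\omega|v|^{q+1}\le-E_0\le\frac q{q+1}\int_B\omega|v|^{q+1}.$$
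Insert these bounds into the identity $-\zeta(t)E_0(t)+\int_0^t\zeta E_0'=-\int_0^t\zeta'E_0$. Write $Q_t=B\times(0,t)$ and $\mathcal N=S^{-1}\iint_Q|v|^{q+1}$. For a.e. $t$ we obtain
$$\begin{aligned}\zeta(t)\int_{\{g(t)\le\kappa\lambda\}}&\omega|v(t)|^{q+1}+\int_{Q_t\cap\{g\le\kappa\lambda\}}|Dv|^p\,d\mathfrak m\\&\le CL\lambda\int_{\{g>\kappa\lambda\}}g^{p-1}d\mathfrak m+CL\int_{\{g\le\kappa\lambda\}}g^{p-\gamma}H^\gamma d\mathfrak m+C\mathcal N.\end{aligned}\tag{6.2}$$

**Step 2: integration over the level.** For $\Lambda>0$ put
$$W=\min\{1,\kappa\Lambda/g\}^\varepsilon,\qquad\Psi(r)=r^p\min\{1,\kappa\Lambda/r\}^\varepsilon.$$
Then $\Psi$ is admissible, and $\Psi(g)=g^pW\le(\kappa\Lambda)^\varepsilon g^s\in L^1(\mathfrak m)$.

Integrate (6.2) against the probability measure $\varepsilon\Lambda^\varepsilon\lambda^{-1-\varepsilon}d\lambda$ on $(\Lambda,\infty)$. The integral of $\mathbf 1_{\{g\le\kappa\lambda\}}$ is $W$. The integral of $\lambda\mathbf 1_{\{g>\kappa\lambda\}}$ is at most $2\varepsilon gW/\kappa$. Hence
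$$\operatorname*{ess\,sup}_{t\in I}\ \zeta\int_B\omega|v|^{q+1}W+\int|Dv|^pW\,d\mathfrak m\le CL\int\big(\varepsilon+(H/g)^\gamma\big)\Psi(g)\,d\mathfrak m+C\mathcal N.\tag{6.3}$$
The right side is finite.

**Step 3: $v\in L^p_{\rm loc}$.** Take $\Lambda=1/\kappa$, so that $W=h^{-\varepsilon}$ with $h=\max\{1,g\}\in L^s(Q')$. Fix $\varkappa=\varkappa(n,p)\in(p,p^*)$. If $\varepsilon$ is small in terms of $n,p,q$, then by (6.3) Lemma 2.3 applies with $\mu=q+1$, and $r(\varepsilon)>p$. Since $Q$ was arbitrary, $v\in L^p_{\rm loc}(\Omega_T)$. In particular $H\in L^p(\mathfrak m)$.

**Step 4: $Dv\in L^p_{\rm loc}$.** For $0<\eta<1$, distinguishing the cases $|Dv|\le\eta g$ and $|Dv|>\eta g$ gives
$$\Psi(|Dv|)\le\eta\Psi(g)+\eta^{-1}|Dv|^pW.$$
Insert this in (5.1), with a small $\eta$ independent of $L$, and absorb. This gives
$$\int\Psi(g)\,d\mathfrak m\le C\int|Dv|^pW\,d\mathfrak m+C\int H^p\,d\mathfrak m.$$
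Now use (6.3), and (5.2) with a new $\eta$. With some $C_4\ge1$,
$$\int\Psi(g)\,d\mathfrak m\le C_4L(\varepsilon+\eta^\gamma)\int\Psi(g)\,d\mathfrak m+CL\eta^{-p-1}\int H^p\,d\mathfrak m+C\mathcal N.$$
If $\varepsilon\le\eta^\gamma=1/(4C_4L)$, the first term on the right can be absorbed. The remaining bound does not depend on $\Lambda$. Letting $\Lambda\to\infty$ gives $g\in L^p(\mathfrak m)$, and so $v\in V^p$.

Since $L\ge1$, all the restrictions on $\varepsilon$ are met by $\varepsilon=c_*(n,N,p,q)/L$. ∎

## 7. Proof of Corollary 4, and sharpness

**Proof of (a).** Take $p=2$, $q=1/m$, $\theta=1$ and $v=u^m$. The condition $m>m_c$ means $q+1<2^*$, so (R) holds. Theorem 3 gives $v\in V^2$. As in the proof of Corollary 2, $v\in L^r_{\rm loc}$ for some $r=r(n,m)>\max\{2,q+1\}$. Theorem 1 then gives $v\in V^s$ with $s=2+c_*/L$.

**Proof of (b).** We interpolate (a) with the classical estimate for negative powers. Since $\alpha>\frac{m-1}2$, there is $\beta\in(0,1/m)$ with
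$$\vartheta:=\frac{2(1-\alpha/m)}{1+\beta}\in[0,1).$$
For $0<\eta<1$, the function $h_\eta(u)=-\int_0^u(z^m+\eta)^{-\beta}dz$ is convex on $[0,\infty)$, and $|h_\eta(u)|\le u^{1-m\beta}/(1-m\beta)$.

The convexity argument of Lemma 4.2 applies with $\varphi=-\omega(v+\eta)^{-\beta}$. Since $|D\omega|^2/\omega$ is bounded, Young's inequality gives
$$\partial_t\int_B\omega h_\eta(u)+\frac\beta2\int_B\omega(v+\eta)^{-1-\beta}|Dv|^2\le C(\beta,L,R)\int_B(v+\eta)^{1-\beta}.$$
Integrate against a nonnegative cutoff in $C_c^\infty(I)$. This shows that $(v+\eta)^{-(1+\beta)/2}|Dv|$ is bounded in $L^2_{\rm loc}$, uniformly in $\eta$. Moreover,
$$|D(v+\eta)^{\alpha/m}|\le\big[(v+\eta)^{-(1+\beta)/2}|Dv|\big]^\vartheta|Dv|^{1-\vartheta}.$$
By (a) and Hölder's inequality, the right side is bounded in $L^{s_1}_{\rm loc}$, where $\frac1{s_1}=\frac\vartheta2+\frac{1-\vartheta}s<\frac12$. Letting $\eta\downarrow0$ gives $u^\alpha\in V^{s_1}$. ∎

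**The order $1/L$ is optimal for $p=2$ and $n,N\ge2$.** It suffices to take $n=N=2$, since one can add dummy variables and zero components. For small $a\ne0$, consider the classical radial stretching
$$v=|x|^{a-1}x,\qquad A=\frac{1+a^2}{2a}\operatorname{cof}Dv.$$
Then $\operatorname{div}A=0$, $A\cdot Dv=|Dv|^2$ and $|A|=L|Dv|$, with $L=\frac{1+a^2}{2|a|}$. So for any given $q$ and small $|a|$, the map $v\in L^{q+1}_{\rm loc}$ is a stationary solution with $\theta=1$ and $F=f=0$.

We have $Dv\in L^s_{\rm loc}$ exactly when $s<\frac2{1-a}=2\pm\frac{1+o(1)}L$, the sign being that of $a$. Positive $a$ shows optimality in Theorem 1, and negative $a$ shows it in Theorem 3.

**The hypothesis $v\in L^{q+1}_{\rm loc}$ in Theorem 3 cannot be lowered in general.** For $n\ge3$, $m=m_c$ and a suitable $c>0$, the function
$$u=\big(c\,(T-t)|x|^{-2}\big)^{1/(1-m)}$$
solves $u_t=\Delta u^m$ in distributions. Both $|Du^m|^2$ and $u^{m+1}$ are locally comparable to $|x|^{-n}$. So $v=u^m$ lies in $V^s\cap L^r_{\rm loc}$ for all $s<2$ and $r<q+1$, but not in $V^2$.

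**The threshold in Corollary 4(b) is optimal.** Near the free boundary of the Barenblatt solution, $|Du^\alpha|$ is comparable to the distance to that boundary raised to the power $\frac\alpha{m-1}-1$. This is not square integrable when $0<\alpha\le\frac{m-1}2$.
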